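\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\tB}{\widetilde B}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Finite module categories and vertex-IRF transformations]
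{Finite module categories over quantum groups and vertex-IRF transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group and $q$ a complex number that is not a root of
unity. We classify the semisimple module categories over $\Rep_q(G)$ with
finitely many simple objects and polynomial growth, making no assumption on
their fusion rules. We deduce that if the center of $G$ is connected, then
every dynamical twist over a finite subgroup of the torus is a vertex-IRF
transform of a constant twist, whereas the exchange twist of a simple group
can be such a transform only in type $A$.
\end{abstract}
\maketitle

\section{Introduction}

We study two questions about a quantum group whose parameter $q$ is not a root
of unity. The first asks for its ``finite subgroups'', by which we mean the
module categories with finitely many simple objects and polynomial growth. The
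second asks which of its IRF models can be turned into vertex models.

Etingof and Nikshych \cite{EN1} put the second question in algebraic form. An
IRF model is represented by a dynamical twist, a vertex model by a constant
twist, and a vertex-IRF transformation converts one into the other. For a finite
group they determined which dynamical twists arise in this way from $1\ot1$.
They used their classification \cite{EN2}, which Ostrik \cite{O} recast in terms
of module categories. For quantum groups, finite module categories were
classified for $SL_2$ by Etingof and Ostrik \cite{EO}. In higher rank, the
results known to us in the literature prescribe the fusion rules. They concern
one simple object, for $SL_3$ \cite{Oh} or in the unitary setting \cite{NY}, or
the fusion rules of the flag manifold in type $A$ \cite{Ho}.

We show that the only fusion rules that occur are those of finite subgroups of
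the maximal torus. Thus, in every rank, the non-abelian part of the McKay
correspondence disappears under quantization. We then list all the module
categories. Each is determined by a lattice, a bicharacter, and a triple of the
kind found by Belavin and Drinfeld \cite{BD}. Twists attached to such triples
were first constructed in general in \cite{ESS}.

This gives two results on vertex-IRF transformations. If the center of $G$ is
connected, every dynamical twist over a finite subgroup of the torus comes from
a constant twist. On the other hand, the exchange twist of a simple group can
come from a constant twist only for $SL_n$, where the transformation is known
\cite{CG,BRT}. The quasi-classical version of the latter statement goes back to
\cite{BDF}. Ours holds at fixed $q$, assumes no regularity of the
transformation, and allows it to have multiplicities.

Several ingredients are borrowed. The modular automorphism plays a central part
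in \cite{NY}. The two families of derivations in Section 4 are those of
Berenstein and Schmidt \cite{BS}. The construction in Section 6 is a quantum
counterpart of the birational Poisson maps of \cite{GSV}. We also rely on the
classification of coideal subalgebras by Heckenberger and Schneider \cite{HS}.

The paper is arranged as follows.

In Section 2 we fix definitions and state the classification theorem.

In Section 3 we show that the algebra attached to a module category has a
canonical grading of classical size.

In Sections 4 and 5 we localize this algebra and determine its structure.

In Section 6 we prove the classification theorem.

In Section 7 we apply it to vertex-IRF transformations.

\section{Module categories and dynamical twists}

\subsection{Notation}
Let $G$ be a connected complex reductive group with maximal torus $T$, character
lattice $P$, Weyl group $W$ and simple roots $\al_i$, $i\in\Gamma$. Let $Q$ be
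the root lattice, $Q_+$ its positive cone and $p$ Kostant's partition function.
Fix a $W$-invariant positive definite rational form on $P\ot\Q$ for which short
roots have square $2$. Put $|\la|=(2\rho,\la)$, so that $|\al_i|=(\al_i,\al_i)$.

Let $q\in\C^\times$ not be a root of unity, and fix $\log q$. Let $K_\la$ act on
vectors of weight $\nu$ by $q^{(\la,\nu)}$, and put $K_i=K_{\al_i}$. Let $U$ be
the quantized enveloping algebra in the conventions of \cite{J}, with $F_i$
rescaled:
\begin{gather*}
\Delta E_i=E_i\ot1+K_i\ot E_i,\qquad \Delta F_i=F_i\ot K_i^{-1}+1\ot F_i,\\
[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1}).
\end{gather*}
All $U$-modules are $P$-graded. The finite-dimensional ones form a semisimple
tensor category $\cC=\Rep_q(G)$ with simple objects $V_\la$. We write $V[\mu]$
for weight spaces, and $\dim_qV=\Tr(K_{2\rho}|V)$.

The algebra $U^+$ is a domain, and is unchanged by $q\mapsto q^{-1}$. It carries
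operators $r_i,r_i'$ with $r_iE_j=r_i'E_j=\delta_{ij}$ and
\[
r_i(uu')=q^{(\al_i,\beta')}r_i(u)u'+u\,r_i(u'),\qquad
r_i'(uu')=r'_i(u)u'+q^{(\al_i,\beta)}u\,r_i'(u')
\]
for $u\in U^+_\beta$, $u'\in U^+_{\beta'}$. We use two standard facts
\cite[Chapters 4, 6, 8]{J}.
\begin{enumerate}
\item[(U1)] Each $r_i$ commutes with each $r'_j$. The words of weight $\beta$ in
the $r_i$ (or in the $r_i'$), modulo the Serre relations, are in perfect duality
with $U^+_\beta$, which has dimension $p(\beta)$.
\item[(U2)] The Serre expressions are primitive. Hence a Serre expression in skew
derivations of the types occurring in $\Delta$ is a skew derivation. Also, if
$a_ib_j=q^{\eps(\al_i,\al_j)}b_ja_i$ with $\eps=\pm1$ fixed, then a Serre
expression in the $a_i+b_i$ is the sum of those in the $a_i$ and in the $b_i$.
\end{enumerate}

\subsection{Galois algebras}
By a \emph{finite module category} we mean an indecomposable semisimple
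$\cC$-module category $\cM$ with a finite set $X$ of simple objects. It has
\emph{polynomial growth} if the lengths of the objects $V_\la\ot m$, $m\in X$,
are bounded by a polynomial in $\la$. At $q=1$, the basic examples are the
categories $\Rep(K)$ for finite subgroups $K\subset G$.

Let $B$ be the sum of the internal Hom's between simple objects. It is a
$U$-module algebra and a direct sum of objects of $\cC$, and
\[
\Phi(V):=\Hom_U(V,B)=\bigoplus_{m,m'\in X}\Hom(V\ot m',m)
\]
is finite-dimensional. The invariants of $B$ form the algebra $\C^X$, spanned by
orthogonal idempotents $e_m$. All $e_mBe_{m'}$ are nonzero, and multiplication
gives bijections
\begin{equation}\label{gal}
\Phi(V)\ot_{\C^X}\Phi(V')\to\Phi(V\ot V').
\end{equation}
We call an algebra with these properties a \emph{Galois algebra}. A Galois
algebra is the same as a tensor functor to $\C^X$-bimodules. So isomorphism
classes of Galois algebras correspond to equivalence classes of finite module
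categories \cite{O}.

\subsection{Dynamical twists}
Let $A\subset T$ be a closed subgroup with character group $A^*$. A
\emph{dynamical twist} over $A$ assigns to each $\la\in A^*$ a natural
automorphism $J(\la)$ of $V\ot V'$ that commutes with $A$, is the identity if
$V$ or $V'$ is trivial, and satisfies
\[
J^{12,3}(\la)J^{12}(\la-h^{(3)})=J^{1,23}(\la)J^{23}(\la).
\]
Here $h^{(i)}$ denotes the weight in the $i$th factor. This equation is the
pentagon axiom for a module category $\cM_J$ with simple objects $m_\la$ and
$V\ot m_\la=\bigoplus_\mu V[\mu]\ot m_{\la-\mu}$. The twist is \emph{constant}
if $A=1$.

Following \cite{EN1}, we call $J$ a \emph{vertex-IRF transform} of a constant
twist $\bar J$ if there are natural automorphisms $x(\la)$ of $V$ with
\[
J(\la)=\Delta(x(\la))\,\bar J\,x^2(\la)^{-1}x^1(\la-h^{(2)})^{-1}.
\]
This formula says that $x$ is a module structure on the functor
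$\cM_J\to\cM_{\bar J}$ that sends every simple object to the simple object.

\subsection{The classification theorem}
\begin{definition}
A \emph{datum} $(P_0,\omega,\tau)$ consists of a sublattice $P_0\subset P$ of
finite index, an alternating bicharacter $\omega:P_0\times P_0\to\C^\times$, and
a map $\tau$ from a subset $\Gamma_1\subset\Gamma$ to $\Gamma$. We require that
for $i\in\Gamma_1$ and $j=\tau(i)$,
\begin{equation}\label{link}
\gamma_i:=\al_j-\al_i\in P_0,\qquad
\omega(\al_j-\al_i,\la)=q^{(\al_i+\al_j,\la)}\quad(\la\in P_0).
\end{equation}
\end{definition}

\begin{lemma}\label{bd}
Given $P_0$, $\omega$ and $i$, at most one $j$ satisfies \eqref{link}. In a
datum, $\tau$ is an isometry without cycles, that is, a Belavin--Drinfeld
triple, and the $\gamma_i$ are part of a basis of $Q$. Every such $\tau$ occurs
in a datum with $P_0=P$.
\end{lemma}
\begin{proof}
If $j,j'$ both satisfy \eqref{link}, then
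$\omega(\gamma,\la)=q^{(\gamma,\la)}$ for $\gamma=\al_j-\al_{j'}$. Taking
$\la=\gamma$ gives $\gamma=0$. The identity
$\omega(\gamma_i,\gamma_k)\omega(\gamma_k,\gamma_i)=1$ says that $\tau$ is an
isometry. Multiplying \eqref{link} along a cycle would give
$q^{2(\sum\al_i,\la)}=1$ on $P_0$, which is impossible. Hence the $\gamma_i$ and
the $\al_k$ with $k\notin\Gamma_1$ form a basis of $Q$.

Conversely, for such $\tau$ the rule
$\theta(\gamma_i,\cdot)=(\al_i+\al_{\tau(i)},\cdot)$ is skew on the span of the
$\gamma_i$. Extend it to a skew form $\theta$ on $P\ot\Q$, and put
$\omega=q^\theta$.
\end{proof}

\begin{theorem}\label{main}
The equivalence classes of finite module categories of polynomial growth over
$\cC$ are in bijection with the data $(P_0,\omega,\tau)$. The category attached
to a datum has the form $\cM_J$, where $J$ is a dynamical twist over the finite
subgroup of $T$ dual to $P/P_0$.
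\end{theorem}

\begin{corollary}
\begin{enumerate}
\item[(i)] Let $K\subset G$ be a finite subgroup. If some module category over
$\cC$ has the fusion matrices of $\Rep(K)$, then $K$ is abelian.
\item[(ii)] Suppose that $\cC$ has a surjective tensor functor to a fusion
category which takes each $V$ to an object of Frobenius--Perron dimension
$\dim V$. Then all simple objects of that category are invertible.
\end{enumerate}
\end{corollary}
\begin{proof}
In both cases we have a finite module category of polynomial growth, whose
Perron--Frobenius vector lists the dimensions of the simple objects. By Theorem
\ref{main} this vector is constant, and one of its entries is $1$.
\end{proof}

\begin{example}
For $SL_2$ a datum is just a sublattice of $\Z$, and the fusion graph is a cycle.
This agrees with \cite{EO}, which also shows that the growth condition cannot be
dropped.
\end{example}

\section{The modular grading}

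In Sections 3--5, $B$ is a Galois algebra of polynomial growth. Choose numbers
$a_m\ne0$. Let $h:B\to\C$ be the invariant functional with $h(e_m)=a_m$.

\begin{lemma}\label{haar}
The form $h(ab)$ pairs the isotypic components of types $V$ and $V^*$ perfectly.
There is an automorphism $\sigma$ of $B$, fixing $\C^X$, with
$h(ab)=h(\sigma(b)a)$. The automorphism $g=\sigma K_{2\rho}^{-1}$ commutes with
$U$. If all $a_m=1$, then
\begin{equation}\label{trace}
\Tr(g\,|\,\Phi(V)e_m)=\dim_qV\qquad(m\in X).
\end{equation}
For general $a_m$, the map $g$ gets multiplied by $a_{m'}/a_m$ on $e_mBe_{m'}$.
\end{lemma}
\begin{proof}
The last statement is clear, so let all $a_m=1$. Let $V$ be simple, and let
$v_k,v^k$ be dual bases of $V,V^*$. Choose a basis
$\varphi_a\in e_{m_a}\Phi(V)e_{m_a'}$ of $\Phi(V)$. By \eqref{gal} there are
$\psi_a\in e_{m'_a}\Phi(V^*)e_{m_a}$ with
$\sum_a\psi_a(f)\varphi_a(v)=f(v)\cdot1$.

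The elements $n_{ab}=\sum_k\varphi_a(v_k)\psi_b(v^k)$ are invariant, and
$\sum_bn_{ab}\varphi_b=\varphi_a$. So $n_{ab}=\delta_{ab}e_{m_a}$. Every
invariant functional on $V\ot V^*$ is a multiple of $f(K_{2\rho}^{-1}v)$, whence
\[
h(\varphi_a(v)\psi_b(f))=\delta_{ab}\,f(K_{2\rho}^{-1}v)/\dim_qV .
\]
The same holds for $V^*$, so the pairing is perfect. Therefore $\sigma$ exists,
and it is multiplicative and fixes $\C^X$ by uniqueness.

Write $h(\psi_b(f)\varphi(v))=\beta_b(\varphi)f(v)$. Then
$\sigma(\varphi(v))=(g\varphi)(K_{2\rho}v)$, where
$g\varphi=\dim_qV\sum_b\beta_b(\varphi)\varphi_b$. The choice of the $\psi_a$
gives $\sum_{a:\,m'_a=m}\beta_a(\varphi_a)=1$, which is \eqref{trace}.
\end{proof}

Fix once and for all a homomorphism $\val:\C^\times\to\Q$ with $\val(q)=1$. Let
$\Phi(V)_d$ be the sum of the generalized eigenspaces of $g$ whose eigenvalues
have $\val$ equal to $d$. Let $N_{V,d}$ be the matrix
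$(\dim e_m\Phi(V)_de_{m'})$.

\begin{proposition}\label{grading}
One can choose the $a_m$, and a unit vector $c=(c_m)$ with positive entries, so
that $c$ is a left and a right eigenvector of every $N_{V,d}$, with eigenvalue
$\sum_{|\mu|=d}\dim V[\mu]$. This condition determines the grading uniquely.
\end{proposition}

We shall use the theorem of Boyd and Smyth \cite{Bo,Sm}. It says that an integer
Laurent polynomial in several variables with Mahler measure $1$ is, up to sign, a
monomial times a product of cyclotomic polynomials evaluated at monomials.

\begin{proof}
\emph{Step 1: the joint spectrum.} Start with $a_m=1$. The eigenvalues of $g$ on
all the $\Phi(V)$ generate a group $\Lambda$, which is finitely generated because
$\cC$ is. Write $\Lambda=\Lambda_0\times\Lambda_1$, with $\Lambda_0$ free and
$\Lambda_1$ finite. Record the eigenvalues of $g$ on the spaces
$e_m\Phi(V)e_{m'}$ in a matrix over $\Z[\Lambda]$. By \eqref{gal}, this defines a
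ring homomorphism $N:\Z[P]^W\to\mathrm{Mat}_X(\Z[\Lambda])$. Over an
algebraically closed field $\Omega\supset\C$, every joint eigenvalue of a
representation of $\Z[P]^W$ has the form $V\mapsto\sum_\mu\dim V[\mu]\,t(\mu)$,
with $t\in\Hom(P,\Omega^\times)$.

If $N$ is evaluated at a unitary character of $\Lambda$, then every $t(\mu)$ has
modulus $1$. Indeed, by Weyl's formula $\sum_we^{kw\mu}$ is a signed sum of at
most $|W|$ irreducible characters with highest weights $O(k)$. So
$\sum_wt(w\mu)^k$ grows at most polynomially in $k$. Hence $t(\mu)$, and likewise
$t(-\mu)$, has modulus at most $1$.

It follows that the monic polynomial
\[
\prod_{\chi\in\Lambda_1^*}\det\,\chi N\Bigl(\prod_{\nu\in W\mu}(z-e^\nu)\Bigr)
\in\Z[\Lambda_0][z]
\]
has Mahler measure $1$. So each of its roots has a power in $\Lambda_0$. Thus the
joint eigenvalues of each $\chi N$ have $t(\mu)=\zeta(\mu)\phi(\mu)$, where
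$\zeta\in T$ has finite order and $\phi\in\Hom(P,\Lambda_0\ot\Q)$.

For $u\in\C$, consider the matrices
\[
\mathsf n_V(u)=\sum_dN_{V,d}\,e^{du},\qquad
\mathsf t_V(u)=\sum_d\bigl(\Tr(g\,|\,e_m\Phi(V)_de_{m'})\bigr)_{m,m'}\,e^{du}.
\]
They are the specializations of $N$ under $a\mapsto e^{u\val(a)}$ and
$a\mapsto ae^{u\val(a)}$. So the joint eigenvalues of $\mathsf n(u)$ form $|X|$
branches
\[
V\mapsto\sum_\mu\dim V[\mu]\,\zeta_k(\mu)e^{(\eta_k,\mu)u},
\]
with $\zeta_k$ of finite order and $\eta_k\in P\ot\Q$. Those of $\mathsf t(u)$
form branches $V\mapsto\sum_\mu\dim V[\mu]\,t(\mu)e^{u\val t(\mu)}$ with
$t\in T$. By \eqref{trace} at $u=0$, one of the latter is
\begin{equation}\label{branch}
V\mapsto\sum_\mu\dim V[\mu]\,q^{|\mu|}e^{|\mu|u}.
\end{equation}

\emph{Step 2: the Perron--Frobenius vector.} For real $u$ and a suitable $V$, the
matrix $\mathsf n_V(u)$ has positive entries. Its Perron--Frobenius vector is
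analytic in $u$ and is a joint eigenvector. So it belongs to a single branch
$(\zeta,\eta)$, of multiplicity one. We may take $\eta$ dominant. The projection
$\Pi(u)$ onto this branch is a rational function of $e^{u/n}$ for some $n$. It is
regular wherever the branch meets no other branch in $T/W$.

Suppose that $\zeta e^{u\eta}=w(\zeta_ke^{u\eta_k})$ with
$\operatorname{Re}u\neq0$. Taking absolute values gives $\eta=w\eta_k$, and then
$\zeta=w\zeta_k$. So distinct branches meet only at imaginary $u$. The pairing in
Lemma \ref{haar} is $g$-invariant, so
$\mathsf n_{V^*}(u)=\mathsf n_V(-u)^t$. For imaginary $u$ the matrices are
therefore normal, and $\Pi(u)$ is bounded. We conclude that $\Pi$ is a Laurent
polynomial in $e^{u/n}$.

For real $u$, the matrix $\Pi(u)$ has positive entries and trace $1$. Its
diagonal entries are thus bounded, hence constant. Since $\Pi$ has rank one,
$\Pi_{mm'}\Pi_{m'm}=\Pi_{mm}\Pi_{m'm'}$, so every entry is a monomial. Therefore
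\[
\Pi_{mm'}(u)=c_mc_{m'}e^{(\delta(m)-\delta(m'))u},\qquad c_m>0,\ \delta(m)\in\Q.
\]
Now choose $a_m$ with $\val(a_m)=\delta(m)$. This conjugates $\mathsf n$ and
$\mathsf t$ and makes $\Pi$ constant, and only this choice of the differences
$\val(a_m)-\val(a_{m'})$ does so. Then $c$ is a left and a right eigenvector of
$N_{V,d}$, with eigenvalue $\sum_{(\eta,\mu)=d}\zeta(\mu)\dim V[\mu]$.

\emph{Step 3: $\eta=2\rho$.} We have $\Phi(V_\la)_d=0$ for $d>(\eta,\la)$.
Comparing with \eqref{branch} as $u\to+\infty$ gives $(\eta-2\rho,\la)\geq0$ for
all dominant $\la$. So $\eta-2\rho=\sum_ib_i\al_i$ with $b_i\ge0$.

Suppose that $(\eta,\al_j)>0$. Take a dominant $\la$ that is orthogonal to the
$\al_i$ with $i\ne j$ but not to $\al_j$. Then $N_{V_\la,(\eta,\la)}$ has
eigenvalue $\zeta(\la)$, which must be $1$. A nonnegative integer matrix that
fixes a positive vector on both sides has norm $1$, so it is a permutation
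matrix. Hence the leading coefficient of $\mathsf t_{V_\la}(u)$ is invertible,
and all its eigenvalues grow like $e^{(\eta,\la)u}$. By \eqref{branch},
$(\eta,\la)=|\la|$, that is, $b_j=0$. Consequently
\[
(\eta-2\rho,\eta-2\rho)=-\sum_ib_i|\al_i|\leq0,
\]
and $\eta=2\rho$. Finally, $\zeta(\la)$ is the eigenvalue of $N_{V_\la,|\la|}$
for every dominant $\la$. So it is nonnegative, and $\zeta=1$.
\end{proof}

\section{Localization}

Choose $h$ as in Proposition \ref{grading}. Define the \emph{degree} on $B$ as
$\val$ of the eigenvalues of $\sigma$. Thus $B$ is graded by weight and degree,
and $E_i,F_i$ have bidegrees $\pm(\al_i,|\al_i|)$. For a $\C^X$-bimodule $R$, put
$\dim_cR=\sum c_mc_{m'}\dim e_mRe_{m'}$.

By Proposition \ref{grading}, the highest weight vectors of weight $\la$ have
degrees $\geq0$. Those of degree zero form a bimodule whose dimension matrix is a
permutation preserving $c$. Let $s_\la$ be a generator of this bimodule on both
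sides, and put $S_\la=Us_\la\cong V_\la$. The product map
$S_\la\ot S_\mu\to B$ lies in $\Phi(V_\la\ot V_\mu)_{-|\la+\mu|}$, so it factors
through $V_{\la+\mu}$. By \eqref{gal}, $s_\la s_\mu$ equals $s_{\la+\mu}$ times a
unit of $\C^X$.

\begin{lemma}\label{ore}
The $s_\la$ are not zero divisors, and with the units of $\C^X$ they generate an
Ore set. The localization $\tB$ is a $U$-module algebra, and $B$ is the sum of
its finite-dimensional submodules.
\end{lemma}
\begin{proof}
The $U$-stable left ideal $BS_\la$ is a $\C^X$-bimodule. By Lemma \ref{haar} it
contains every $e_m$. So $BS_\la=B$, and similarly $S_\la B=B$.

Let $s=s_\la$, and let $b$ be homogeneous with $sb=0$. Then $sE_i(b)=0$, and
$F_i(s)K_i^{-1}(b)+sF_i(b)=0$. If $F_is\ne0$, then $sF_i(s)$ and $F_i(s)s$ are
nonzero vectors in a one-dimensional weight space of $Us^2$. In all cases we get
$s^2F_i(b)=0$. So the elements killed by some $s_\la$ form a submodule. If $V$ is
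a finite-dimensional submodule of it, then $s_\la V=0$ for some $\la$. Applying
the $F_i$ gives $S_\la V=0$, so $V=0$. The other side is treated in the same way.

Let $B(\la;\beta,k)$ consist of the elements of weight $\la-\beta$ and degree $k$
in the sum of the isotypic components of types $V_{\la-\gamma}$,
$\gamma\in Q_+$. By Proposition \ref{grading}, $\dim_cB(\la;\beta,k)$ is
independent of $\la$ when all $(\la,\al_i)$ are large. For such $\la$, left and
right multiplication by $s_\mu$ are therefore bijections onto
$B(\la+\mu;\beta,k)$. This implies the Ore conditions.

Skew derivations extend uniquely to an Ore localization. The defining relations
of $U$ act by skew derivations, so they persist. Finally, let $V\subset\tB$ be a
finite-dimensional submodule. Then $Vs_\la\subset B$ for some $\la$, hence
$VS_\la\subset B$, and $V\subset VS_\la B\subset B$.
\end{proof}

Let $Y\subset\tB$ be the subalgebra killed by all $E_i$. It is the localization
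of the algebra of highest weight vectors of $B$. So it has no elements of
negative degree, and its component of weight $\nu$ and degree $k$ satisfies
\begin{equation}\label{dim}
\dim_cY_{\nu,k}=\sum_{\beta\in Q_+,\ |\beta|=k}p(\beta).
\end{equation}
Put $Y_0=\bigoplus_\nu Y_{\nu,0}$. Each $Y_{\nu,0}$ is generated over $\C^X$ by a
unit, and conjugation by these units defines an action of $P$ on $X$.

If $(\la,\al_i)\ne0$, then a scalar multiple $x_i$ of $F_i(s_\la)s_\la^{-1}$
satisfies $E_jx_i=\delta_{ij}$. It has bidegree $(-\al_i,-|\al_i|)$. It is the
only such element, because $Y$ has no negative degrees. Let $\mathcal N$ be the
subalgebra generated by the $x_i$.

\begin{lemma}\label{factor}
We have $\mathcal N\cong U^+$, and multiplication $\mathcal N\ot Y\to\tB$ is
bijective.
\end{lemma}
\begin{proof}
On words in the $x_i$, the operator $E_j$ acts as $r_j'$ with parameter $q^{-1}$.
An element of $\mathcal N$ of negative degree killed by all $E_j$ is zero. By
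(U1), $\mathcal N\cong U^+$, and the action of $U^+$ on $\mathcal N$ gives a
perfect pairing in each weight.

We have $u(na)=u(n)a$ for $u\in U^+$, $n\in\mathcal N$, $a\in Y$. This proves
injectivity. Given $b\in\tB$, take a maximal $\beta$ with $U^+_\beta b\ne0$, and
let $u_k\in U^+_\beta$, $n_k\in\mathcal N$ be dual bases. Then $u_kb\in Y$, and
$b-\sum n_k\,(u_kb)$ is killed by $U^+_\beta$. Surjectivity follows by induction.
\end{proof}

Define operators on $\tB$ by
\[
D_ib=x_iK_i(b)-bx_i,\qquad \delta_ib=bx_i-x_iK_i^{-1}(b),\qquad \p_i=F_i-\delta_i.
\]
They have bidegree $(-\al_i,-|\al_i|)$, and
\[
D_i(ab)=D_i(a)K_i(b)+aD_i(b),\qquad \p_i(ab)=\p_i(a)K_i^{-1}(b)+a\p_i(b).
\]

\begin{lemma}\label{der}
\begin{enumerate}
\item[(i)] The $D_i$ and $\p_i$ preserve $Y$ and kill $Y_0$. Moreover,
$[E_j,\p_i]=0$ and $\p_ix_j=0$.
\item[(ii)] We have $\p_iD_j=q^{(\al_i,\al_j)}D_j\p_i$, and each of the two
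families satisfies the Serre relations.
\item[(iii)] The common kernel in $Y$ of all the $D_i$ and $\p_i$ is $Y_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The Leibniz rule gives $E_jD_ia=0$ for $a\in Y$, and
$[E_j,\delta_i]=\delta_{ij}(K_i-K_i^{-1})$. So $[E_j,\p_i]=0$. The elements
$\p_ix_j$, $D_iY_0$ and $\p_iY_0$ lie in $Y$ and have negative degree, so they
vanish.

(ii) The first formula follows from $\p_ix_j=0$. Let $x_i^l,x_i^r$ denote left
and right multiplication by $x_i$. Then
\[
F_i=-x_i^lK_i^{-1}+\p_i+x_i^r .
\]
Each of these three families commutes with the later ones as in (U2), with
$\eps=1$. The first and third satisfy the Serre relations by Lemma \ref{factor},
and so do the $F_i$. Hence so do the $\p_i$. The same argument applies to
$D_i=x_i^lK_i-x_i^r$.

(iii) Let $a$ be a homogeneous element of the common kernel. Multiplying by a
unit of $Y_0$, we may assume that it has weight zero. Then
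$\delta_ia=-D_ia=0$, so $F_ia=0$. Thus $a$ is invariant, and $a\in\C^X$ by Lemma
\ref{ore}.
\end{proof}

By (iii), suitable derivatives of a nonzero element of $e_mYe_{m'}$ give a
nonzero element of $e_mY_0e_{m'}$. So $P$ acts transitively on $X$. Let $P_0$ be
the stabilizer, and fix $e=e_m$. Then $eY_0e$ is a twisted group algebra of
$P_0$. Define $\omega$ by $aa'=\omega(\la,\la')a'a$ for $a,a'\in eY_0e$ of
weights $\la,\la'$. It does not depend on $m$. The graded algebra $Y_0$ is the
algebra of matrices over $eY_0e$ indexed by $P/P_0$, with the grading shifted by
coset representatives. So it is determined by $(P_0,\omega)$.

For $\eps=\pm1$, let $Y^\eps=Y_0\ot U^+$, with the relation
\begin{equation}\label{model}
ua=q^{\eps(\beta,\la)}au\qquad(u\in U^+_\beta,\ a\in Y_{\la,0}).
\end{equation}
Give $U^+_\beta$ the bidegree $(\beta,|\beta|)$. Let $r_i$, with parameter
$q^\eps$, act on the second factor. It obeys the Leibniz rule of $D_i$ if
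$\eps=1$, and that of $\p_i$ if $\eps=-1$.

\begin{lemma}\label{taylor}
There are bigraded algebra homomorphisms $\pi_\pm:Y\to Y^\pm$, equal to the
identity on $Y_0$, such that $\pi_+D_i=r_i\pi_+$ and $\pi_-\p_i=r_i\pi_-$.
\end{lemma}
\begin{proof}
Define $\pi_+(a)$ by requiring that each word in the $r_i$ applied to it have the
same component in $Y_0$ as the corresponding word in the $D_i$ applied to $a$.
This is possible, in a unique way, by (U1) and Lemma \ref{der}(ii).
Multiplicativity follows because the Leibniz rules agree. The map $\pi_-$ is
defined in the same way.
\end{proof}

\section{Non-degeneracy}

Let $Z\subset Y$ be the common kernel of the $D_i$. The main result of this
section is the following.

\begin{proposition}\label{key}
We have $Z=Y_0$.
\end{proposition}

We show that otherwise there is a normal element of positive degree, and that
this is incompatible with $\sigma$. We need three facts about the subalgebras
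$U^+[w]$ generated by Lusztig's root vectors.
\begin{enumerate}
\item[(F1)] The $Q$-graded subalgebras of $U^+$ stable under all $r_i$ are
exactly the $U^+[w]$, $w\in W$. One has $U^+[w]\subset U^+[w']$ if and only if
$w'=wu$ with $\ell(w')=\ell(w)+\ell(u)$ \cite{HS}. (Stability means that the
product with $U^0$ is a right coideal.)
\item[(F2)] In that case multiplication $U^+[w]\ot T_w(U^+[u])\to U^+[wu]$ is
bijective. Moreover, $T_k^{-1}E_k$ is a multiple of $K_k^{-1}F_k$, and
$[f,F_k]=r_k(f)K_k-K_k^{-1}r_k'(f)$ for $f\in U^+$ \cite[Chapters 6, 8]{J}.
\item[(F3)] For a dominant weight $\la$, the unipotent quantum minor
$z\in U^+[w]$ is a nonzero element of weight $\la-w\la$. Up to a scalar it
depends only on $\la$ and $w\la$. It satisfies $fz=q^{(\mu,\beta)}zf$ for
$f\in U^+[w]_\beta$, where $\mu=\pm(\la+w\la)$ according to conventions
\cite{GY,KO}.
\end{enumerate}
A subscript $+$ will denote the part of positive degree.

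\begin{lemma}\label{normal}
Let $L'\subset L$ be $Q$-graded subalgebras of $U^+$ stable under all $r_i$.
Suppose that $L'\ne\C$ and $LL'_+\subset L'_+L$. Then there are a homogeneous
$z\in L'_+$, $z\neq0$, and $\mu\in P\ot\Q$ with $fz=q^{(\mu,\beta)}zf$ for all
$f\in L_\beta$.
\end{lemma}
\begin{proof}
Write $L'=U^+[w]$ and $L=U^+[wu]$ as in (F1). Choose $k$ such that a reduced word
for $w$ ends in $k$. Then no reduced word for $u$ begins with $k$, so
$E_k\notin U^+[u]$. It follows that $r_k'$ kills $U^+[u]$. Indeed, let
$f\in U^+[u]$ be homogeneous of minimal degree with $r'_kf\ne0$. Then $r_k'f$ is
killed by all $r_j$, so it is a constant, and $f$ is a multiple of $E_k$.

The element $E=T_w(K_k^{-1}F_k)$ is a multiple of the last root vector of $L'$.
For $f\in U^+[u]_\beta$, (F2) shows that
\[
T_w(f)E-q^{(\al_k,\beta)}ET_w(f)
\]
is a nonzero multiple of $T_w(r_kf)$. By hypothesis it lies in $L'_+L$, which
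meets $T_w(U^+[u])$ trivially. So $r_k$ kills $U^+[u]$. By (U1), no weight of
$U^+[u]$ involves $\al_k$. Therefore $u$ fixes the fundamental weight $\varpi_k$,
while $w$ does not. The minor for $\varpi_k$ and $w\varpi_k=wu\varpi_k$ is the
required element.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Multiplying by units of $Y_0$, we see that it suffices to prove $eZe=eY_0e$. The
$x_i$ commute with $e$, since $D_ie=0$. For the rest of the proof we replace
$B,\tB,Y,Y_0,Z,Y^-$ by their corners. Thus $B$ has only constant invariants, and
$Y_0$ is a twisted group algebra of $P_0$, with a basis that we still denote by
$s_\la$. Put $\pi=\pi_-$, and suppose that $Z\ne Y_0$.

\emph{Step 1: two subalgebras of $U^+$.} The algebra $Z$ is stable under the
$\p_i$. The map $\pi$ is injective on $Z$, since a homogeneous element of minimal
degree in its kernel would contradict Lemma \ref{der}(iii). In particular, $Z$ is
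a domain.

Within one weight space of $Y^-$, conjugation by the $s_\la$ separates the
subspaces $s_\nu U^+_\beta$. Indeed, a coincidence of characters would give
$\omega(\gamma,\cdot)=q^{\pm(\gamma,\cdot)}$ for a difference $\gamma\in P_0$ of
two values of $\beta$, and this forces $\gamma=0$. Hence $\pi(Z)=Y_0\ot L'$ and
$\pi(Y)=Y_0\ot L$. Here $L'\subset L$ are $Q$-graded subalgebras of $U^+$ stable
under the $r_i$ with parameter $q^{-1}$, and $L'\ne\C$.

\emph{Step 2: flatness.} We claim that for every right ideal $I$ of $Z$,
\begin{equation}\label{flat}
a\in Y,\ \ D_ja\in IY\text{ for all }j\quad\Longrightarrow\quad a\in Z+IY.
\end{equation}
The map $D=(D_j):Y\to Y^\Gamma$ is left $Z$-linear. On the $j$th copy of $Y$,
shift the bidegree by $(\al_j,|\al_j|)$ and replace $\p_i$ by
$q^{-(\al_i,\al_j)}\p_i$. Then $D$ commutes with the $\p_i$. So its cokernel $R$
is a bigraded $Z$-module, bounded below, with operators $\p_i$ obeying the
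Leibniz rule.

This module is free. To see it, choose homogeneous $\xi_k\in R$ lifting a
$Y_0$-basis of $R/Z_+R$. They generate $R$. Suppose that $\sum z_k\xi_k=0$ is a
nontrivial homogeneous relation, and let $n$ be the least degree of a nonzero
$z_k$. Apply a word in the $\p_i$ of degree $-n$ and reduce modulo $Z_+R$. We
find that every such word kills the $z_k$ of degree $n$. This contradicts the
injectivity of $\pi$ on $Z$.

So $DY$ is a direct summand of $Y^\Gamma$. Thus $DY\cap IY^\Gamma=D(IY)$, which
is \eqref{flat}.

\emph{Step 3: a normal element.} We have $YZ_+\subset Z_+Y$. Indeed, for
$z\in Z_+$ and $a\in Y$ we have $D_j(az)=D_j(a)K_j(z)$. By induction on the
degree of $a$ this lies in $Z_+Y$, and \eqref{flat} gives $az\in Z_++Z_+Y$.

Hence $LL'_+\subset L'_+L$, and Lemma \ref{normal} applies. Let $z\in Z$ map to
the element it provides. Thus $z$ has weight $\gamma$ and degree $|\gamma|>0$,
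and $f\pi(z)=q^{(\mu,\beta)}\pi(z)f$ for $f\in L_\beta$. Replacing $z$ by a
power, we may assume that $\gamma,\mu\in P_0$.

Next, $Yz\subset zY$. By the same induction, \eqref{flat} with $I=zZ$ gives
$az=za'+z'$ with $z'\in Z$. Then $\pi(z')\in\pi(z)\pi(Y)\cap\pi(Z)$. By (F2) this
intersection is $\pi(zZ)$, so $z'\in zZ$.

Left multiplication by $z$ is injective on $Y$. Indeed, it commutes with the
$D_j$, so a homogeneous element of minimal degree in its kernel would lie in the
domain $Z$. Since $z$ commutes with each $x_i$ up to a scalar, Lemma \ref{factor}
now shows that $bz=z\psi(b)$ defines an endomorphism $\psi$ of $\tB$. On $Y$ we
have
\[
D_j\psi=q^{(\al_j,\gamma)}\psi D_j,\qquad \p_i\psi=q^{(\al_i,\mu)}\psi\p_i .
\]
The first formula is the Leibniz rule. For the second, consider the difference of
the two sides. It is killed by $\pi$, by the choice of $z$, and it commutes with
the $D_j$ up to scalars. By induction on the degree it takes values in $Z$, and
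so it vanishes.

\emph{Step 4: an equivariant endomorphism.} Conjugation
$a\mapsto s_\la^{-1}as_\la$ satisfies the same two formulas with $\la$ and $-\la$
in place of $\gamma$ and $\mu$. Put $\bar z=z^2s_{\mu-\gamma}$, which has weight
$\nu=\mu+\gamma$. Define $\Psi$ by $b\bar z=\bar z\Psi(b)$. Then
$\p_i\Psi=q^{(\al_i,\nu)}\Psi\p_i$ on $Y$. Since $D_i\bar z=0$, we also have
$\Psi(x_i)=q^{-(\al_i,\nu)}x_i$. It follows that on all of $\tB$,
\[
E_i\Psi=q^{-(\al_i,\nu)}\Psi E_i,\qquad F_i\Psi=q^{(\al_i,\nu)}\Psi F_i .
\]
So $K_{-\nu}\Psi$ commutes with $U$. By Lemma \ref{ore}, $\Psi$ preserves $B$ and
its isotypic components. In particular, $h\Psi=h$.

\emph{Step 5: the contradiction.} Choose $s=s_\la\in B$ with $t=\bar zs\in B$. We
have $\Psi(s)=\kappa s$ and $\sigma(s)=\kappa's$ for some nonzero scalars, with
$\val\kappa'=0$. Then $\Psi(t)=\kappa t$ and $st=\kappa ts$. For all $b\in B$,
\[
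h(\sigma(t)sb)=h(sbt)=\kappa\,h(t\Psi(b)s)=\kappa\kappa'\,h(st\Psi(b))
=\kappa^{-1}\kappa'\,h(stb)=\kappa'\,h(tsb).
\]
Hence $\sigma(t)=\kappa't$, and $t$ has degree zero. But $t\ne0$ has degree
$2|\gamma|>0$.
\end{proof}

\section{Proof of the classification theorem}

\subsection{The datum of a Galois algebra}
We return to the full algebras. By Proposition \ref{key}, $\pi_+$ is injective.
By \eqref{dim}, it is bijective. We identify $Y$ with $Y^+$, and write $y_j$ for
the generator $E_j\in U^+\subset Y$. Thus $D_iy_j=\delta_{ij}$.

By Lemma \ref{der}(ii), the element $t_{ij}=\p_iy_j$ is killed by all $D_k$. So
it lies in $Y_{\al_j-\al_i,0}$. Applying $\p_i$ to \eqref{model} gives
\begin{equation}\label{central}
t_{ij}\,a=q^{(\al_i+\al_j,\la)}a\,t_{ij}\qquad(a\in Y_{\la,0}).
\end{equation}
In particular, $t_{ij}$ commutes with $\C^X$ and is determined by $et_{ij}e$. A
nonzero solution of \eqref{central} of weight $\al_j-\al_i$ exists exactly when
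\eqref{link} holds, and it is then unique up to a scalar.

By Lemma \ref{bd}, for each $i$ at most one $t_{ij}$ is nonzero. If there is one,
we put $\tau(i)=j$ and $t_i=t_{ij}$. We obtain a datum $(P_0,\omega,\tau)$, which
depends only on the isomorphism class of $B$.

The datum determines $B$. It determines $Y_0$, and hence $Y$ with the operators
$D_i$. The $t_i$ can be rescaled independently by automorphisms of $Y_0$ given by
characters of $P$, because the $\gamma_i$ are linearly independent. So the $\p_i$
are determined up to an automorphism. Next, $\tB=\mathcal N\ot Y$, with
$ax_i=x_iK_i(a)-D_ia$. The operators $E_i$ and $F_i=\delta_i+\p_i$ are known on
generators. Finally, $B$ is the locally finite part of $\tB$.

\subsection{Every datum occurs}
\emph{Step 1: the case $\Gamma_1=\emptyset$.} The algebra $\cO_q(G)$ of matrix
coefficients $c_{f,v}$, with $U$ acting on $v$, is a Galois algebra with $|X|=1$.
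The orthogonality relations give
$\sigma(c_{f,v})=c_{f\circ K_{2\rho},K_{2\rho}v}$. Say that $c_{f,v}$ has
\emph{level} $\nu$ if $f$ is supported on $V[w_0\nu]$. Then $s_\la$ has level
$\la$.

Let $R=\bigoplus R_\nu$ be the graded matrix algebra attached in Section 4 to a
lattice $P_0$ and a bicharacter on it. Then
\[
B_0=\bigoplus_{\nu\in P}\cO_q(G)_{\text{level }\nu}\ot R_\nu
\]
is a Galois algebra of polynomial growth. With $a_m=1$, its automorphism $\sigma$
acts on the first factor only. Its lattice is $P_0$, and its bicharacter is that
of $R$ times a fixed one. So every pair $(P_0,\omega)$ occurs.

The level is a grading of the localization $\tB_0$ preserved by $U$. The $x_i$
and $y_j$ have level zero, and $Y_{\nu,0}$ has level $\nu$. Since $t_{ii}=0$ by
Lemma \ref{bd}, all $t_{ij}$ vanish. Thus $F_i=\delta_i$ on $\tB_0$.

\emph{Step 2: a new action.} Let $(P_0,\omega,\tau)$ be a datum. Take $B_0$ for
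$(P_0,\omega)$, and choose nonzero solutions $t_i$ of \eqref{central} for
$j=\tau(i)$. On $\tB_0=\mathcal N\ot Y_0\ot U^+$, put $\p_i=0$ for
$i\notin\Gamma_1$, and otherwise
\[
\p_i(n\,a\,u)=q^{-(\al_i,\beta-\al_j)}\,n\,a\,t_i\,r'_j(u)
\qquad(j=\tau(i),\ u\in U^+_\beta).
\]
By \eqref{model} and \eqref{central}, $\p_i$ satisfies the Leibniz rule of
Section 4 on $Y$. By (U1), $\p_iD_k=q^{(\al_i,\al_k)}D_k\p_i$. This is exactly
what is needed for the Leibniz rule on $\tB_0$. Clearly $\p_i$ commutes with the
$E_k$, and it has bidegree $(-\al_i,-|\al_i|)$ because $\tau$ is an isometry.

A Serre expression in the $\p_i$ is a skew derivation that kills all generators,
so it is zero. As in Lemma \ref{der}(ii), the operators $F_i=\delta_i+\p_i$
satisfy the Serre relations. We obtain a new $U$-module algebra $\tB$, with the
same multiplication and the same $E_i$ as $\tB_0$. Let $B$ be its locally finite
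part.

\emph{Step 3: $B$ is Galois.} Choose a linear form $\xi:P\to\Z$ with all
$\xi(\gamma_i)>0$, and measure the level by $\xi$. Each $\p_i$ raises it. Let
$\epsilon:\tB\to Y_0$ be the projection that kills $\sum x_i\tB$ and $Y_+$. We
claim that
\begin{equation}\label{frob}
\varphi\mapsto\epsilon\circ\varphi\ \text{ identifies }\Hom_U(V,\tB)
\text{ with }\bigoplus_\nu\Hom(V[\nu],Y_{\nu,0}).
\end{equation}

The right ideal $\sum x_i\tB$ is stable under the $F_k$, and $F_k$ acts on the
quotient $Y$ by $\p_k-D_k$. Denote this action of $U^-$ by $*$. For
$u^\pm\in U^\pm$, $n\in\mathcal N$ and $a\in Y$, we have
\[
\epsilon(u^-u^+(na))=\langle u^+,n\rangle\,\epsilon(u^-*a),
\]
with the perfect pairing of Lemma \ref{factor}. Let $a\in Y_0\ot U^+_\beta$, and
let $u^-$ have weight $-\beta'$. Then $\epsilon(u^-*a)=0$ unless
$|\beta'|=|\beta|$ and either $\beta'=\beta$ or $\xi(\beta')<\xi(\beta)$. For
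$\beta'=\beta$ only the $D_k$ contribute, and they give the perfect pairing of
(U1).

By triangularity, the map $b\mapsto(u^-\ot u^+\mapsto\epsilon(u^-u^+b))$
identifies the weight $\nu$ part of $\tB$ with
\[
\bigoplus_{\beta,\beta'}\Hom\bigl(U^-_{-\beta'}\ot U^+_\beta,\
Y_{\nu+\beta-\beta',0}\bigr).
\]
So for each weight-preserving $f:V\to Y_0$ there is a unique $\varphi$ with
$\epsilon(u\varphi(v))=f(uv)$ for all $u\in U$. By uniqueness $\varphi$ is
$U$-linear. This proves \eqref{frob}.

In particular, $\Hom_U(V,B)$ and $\Hom_U(V,B_0)$ have the same dimension. The
lowest level component of a morphism for the new action is a morphism for the old
one. So $B_0$ is the associated graded of $B$, compatibly with multiplication and
with the isotypic decomposition. Hence \eqref{gal} holds for $B$, and $B$ is
Galois of polynomial growth. By \eqref{frob}, its fusion rules are those of the
subgroup of $T$ dual to $P/P_0$. So it is given by a dynamical twist over that
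subgroup.

\emph{Step 4: the datum of $B$.} The degree on $\tB_0$ induces a grading of $B$.
With $a_m=1$, the functional $h$ of $B$ is homogeneous for this grading, so
$\sigma$ preserves it. The pairing $h(ab)$ is filtered by level, and its
associated graded is the perfect pairing of $B_0$. So $\sigma$ is filtered, with
associated graded the automorphism $\sigma$ of $B_0$. It follows that the grading
just defined is the degree of Section 4.

The two actions agree on $\mathcal N\ot Y_0$, so $Y_{\la,0}\subset B$ for
dominant $\la$. By \eqref{dim} and Lemma \ref{factor}, the localization of $B$ is
all of $\tB$. Its operators $D_i,\p_i$ are the given ones, so its datum is
$(P_0,\omega,\tau)$. This completes the proof of Theorem \ref{main}. \qed

\section{Existence of vertex-IRF transformations}

\subsection{Finite groups}
\begin{theorem}\label{finite}
Suppose that the center of $G$ is connected, as it is for $GL_n$ and for adjoint
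groups. Then every dynamical twist over a finite subgroup of $T$ is a vertex-IRF
transform of a constant twist.
\end{theorem}
\begin{proof}
The category $\cM_J$ is finite of polynomial growth. Let $(P_0,\omega,\tau)$ be
its datum, and let $R$ be the span of the $\gamma_i$. By hypothesis $P/Q$ is
free, so $P/R$ is free by Lemma \ref{bd}. Choose a datum $(P,\omega_1,\tau)$.
Then $\omega/\omega_1$ is an alternating bicharacter of $P_0/R$. It extends to
$P/R$, because $\wedge^2(P_0/R)$ embeds in $\wedge^2(P/R)$. So $\omega$ extends
to a datum $(P,\tilde\omega,\tau)$. Its Galois algebra $B$ corresponds to a
constant twist $\bar J$.

Since the $\gamma_i$ lie in $P_0$, the level modulo $P_0$ is a grading of $B$
preserved by $U$. Let $B'$ be the algebra of matrices indexed by $P/P_0$ whose
$(m,m')$ entry is an element of $B$ of level $m-m'$. It is a Galois algebra. Its
operators $\sigma,D_i,\p_i$ act entrywise, so its datum is $(P_0,\omega,\tau)$.
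By Theorem \ref{main}, it is the algebra of $\cM_J$. The inclusions
$e_mB'e_{m'}\subset B$ define a module functor $\cM_J\to\cM_{\bar J}$ that takes
simple objects to the simple object.
\end{proof}

\begin{remark}
For arbitrary $G$, the proof works whenever $\omega$ extends. The extension can
fail, for instance for $SL_3$ with $\tau(1)=2$, where $P/R\cong\Z\oplus\Z/3$. We
do not decide whether the resulting twists have a vertex form.
\end{remark}

\subsection{The exchange twist}
Let $G$ be simple and simply connected of rank $r$, and let $\la\in P\ot\C$. Let
$\cO_\la$ be the category of finite direct sums of Verma modules $M_\nu$ with
$\nu\in\la+P$. We recall the following from \cite{EV}. For generic $\la$ these
modules are irreducible, and
$V\ot M_\nu=\bigoplus_\beta V[\beta]\ot M_{\nu+\beta}$, the multiplicity spaces
being identified with $V[\beta]$ by expectation values. So $\cO_\la$ is a module
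category. Its dynamical twist $J(\nu)$, over $A=T$, is the \emph{exchange twist}.
It is a rational function of the variables $q^{2(\nu,\al_i)}$. It tends to $1$
when they all tend to $0$, or all to $\infty$, according to conventions.

\begin{theorem}\label{exchange}
Let $\la$ lie outside a suitable countable union of hypersurfaces. Suppose that
there is a nonzero module functor $\cF$ from $\cO_\la$ to a finite module
category $\cM$ of polynomial growth. Then $G=SL_{r+1}$, and the map $\tau$ of
$\cM$ is the Cremmer--Gervais shift $i\mapsto i+1$ or $i\mapsto i-1$, defined on
$r-1$ nodes.

In particular, the exchange twist is not a vertex-IRF transform of a constant
twist unless $G$ is of type $A$.
\end{theorem}
\begin{proof}
By Theorem \ref{main}, $\operatorname{length}(V\ot n)=\dim V$ for simple
$n\in\cM$. So the length of $\cF M_\nu$, as a function of $\nu$, equals its
average over the $\nu+\beta$, where $\beta$ runs over the weights of any $V$. It
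attains its minimum, so it is a constant $l>0$.

Let $(P_0,\omega,\tau)$ be the datum of $\cM$. Let $\mu\in P_0$ be dominant and
orthogonal to the $\al_i$ with $i\in\Gamma_1$, and put $V=V_\mu$. We shall prove
that $\dim V[\beta]\leq l^2$ for all $\beta$.

\emph{Step 1: a subfunctor on $\cM$.} Let $\Psi(b)=s_\mu^{-1}bs_\mu$. Then
$\p_i\Psi=q^{-(\al_i,\mu)}\Psi\p_i$, and $\p_i=0$ unless $(\al_i,\mu)=0$. As in
Step 4 of Proposition \ref{key}, $K_{-\mu}\Psi$ commutes with $U$.

Let $\varphi_\mu\in\Phi(V)$ send the highest weight vector $v_\mu$ to $s_\mu$.
Let $\mathsf c$ be that one of the two braidings of $\cC$ for which
$\mathsf c_{V',V}(v'\ot v_\mu)=v_\mu\ot K_\mu v'$. For $\varphi\in\Phi(V')$, put
$\varphi'=K_{-\mu}\Psi\varphi$. Then
$\varphi\cdot\varphi_\mu=(\varphi_\mu\cdot\varphi')\circ\mathsf c_{V',V}$.
Indeed, this holds on $V'\ot v_\mu$, which generates $V'\ot V$.

For simple $n\in\cM$, the component of $\varphi_\mu$ at $n$ is a morphism from
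$V\ot n$ onto a simple object. Let $k(n)$ be its kernel, and extend $k$
additively to a subfunctor of $V\ot-$. The identity above gives
\begin{equation}\label{stable}
\mathsf c_{V',V}\bigl(V'\ot k(n)\bigr)\subset k(V'\ot n).
\end{equation}

\emph{Step 2: a subfunctor on $\cO_\la$.} For $M\in\cO_\la$, let $k(M)$ be the
largest subobject of $V\ot M$ with $\cF k(M)\subset k(\cF M)$. This is a
subfunctor of $V\ot-$, and it satisfies \eqref{stable} by maximality. Write
$k(M_\nu)=\bigoplus_\beta k_\nu[\beta]\ot M_{\nu+\beta}$. The quotient
$V[\beta]/k_\nu[\beta]$ embeds in the space of morphisms from $\cF M_{\nu+\beta}$
to $(V\ot\cF M_\nu)/k(\cF M_\nu)$. Both objects have length $l$, so
$k_\nu[\beta]$ has codimension at most $l^2$. Also $k(M_\nu)\ne V\ot M_\nu$.

Let $\theta_M$ be the double braiding on $V\ot M$. For $M=M_\nu$, it is a scalar
on each isotypic component, being expressed through the quantum Casimir operator.
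So $\theta_M$ preserves $k(M)$ for every $M$. We have
\[
\mathsf c_{V,V'}^{-1}=\theta_{V'\ot M}^{-1}\,\mathsf c_{V',V}\,(1\ot\theta_M)
\]
on $V'\ot V\ot M$. Therefore \eqref{stable} holds on $\cO_\la$ for both
braidings.

\emph{Step 3: irreducibility.} On multiplicity spaces the two braidings act by
exchange matrices. Take their matrix coefficients with respect to
$v'\in V'[\gamma]$ and $f\in V'[\gamma']^*$. By \eqref{stable}, these are maps
$V[\beta]\to V[\beta+\gamma-\gamma']$ that send $k_\nu$ into $k_{\nu+\gamma'}$.

In the limit where $J\to1$, they become matrix coefficients of the constant
$R$-matrices. Among these are nonzero scalars, for any $\gamma=\gamma'$, and
nonzero multiples of every $E_i$ and $F_i$. Composing, we obtain for any
$\nu,\nu',\beta,\beta'$ maps that send $k_\nu[\beta]$ into $k_{\nu'}[\beta']$,
and whose limits span $\Hom(V[\beta],V[\beta'])$. For $\la$ outside a
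hypersurface, the maps themselves span this space. There are countably many such
conditions. Since $k$ is a proper subfunctor, we get $k=0$. So
$\dim V[\beta]\le l^2$.

\emph{Step 4: conclusion.} Choose $\mu$ orthogonal to no $\al_j$ with
$j\notin\Gamma_1$. Applying the bound to the multiples of $\mu$ gives
$\dim V_{n\mu}=O(n^r)$. By Weyl's dimension formula, at most $r$ positive roots
lie outside the span of the $\al_i$, $i\in\Gamma_1$.

Since $\tau$ has no cycles, there is a node $j\notin\Gamma_1$. The sums of simple
roots along the paths starting at $j$ already give $r$ such roots. There are no
others only if the diagram is of type $A$, the node $j$ is an end, and
$\Gamma_1=\Gamma\setminus\{j\}$. The only isometry without cycles defined on this
set is the shift.
\end{proof}

\begin{remark}
For $SL_n$, a vertex-IRF transformation of the exchange twist was found in the
vector representation by Cremmer and Gervais \cite{CG}, and in universal form by
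Buffenoir, Roche and Terras \cite{BRT}. Theorem \ref{exchange} shows that neither
the type of the group nor the triple in their construction can be changed.
\end{remark}

\end{document}
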